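\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tOmega}{\widetilde\Omega}
\newcommand{\tTheta}{\widetilde\Theta}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}
\newcommand{\nuc}[1]{\|#1\|_{*}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\question}[2]{\begin{center}\fbox{\parbox{0.9\textwidth}{%
\textbf{#1.} \emph{#2}}}\end{center}}

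\title{Lower Bounds for Private Online Convex Optimization\\ beyond the Offline Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online convex optimization under $(\eps,\delta)$-differential privacy against an \emph{oblivious} adversary. For $T$ Lipschitz losses in dimension $d$, the stochastic version of the problem has rate $\tTheta(\sqrt T+\sqrt d/\eps)$, and it has been open whether this regret is attainable on arbitrary sequences fixed in advance. We show that it is not. For $T\ge\sqrt d/\eps$ and $\delta\le 10^{-4}/T$, every private learner has regret
\[
\tOmega\left(\min\left\{d^{3/8}T^{1/4}/\eps^{3/4},\ d^{3/5}/\eps\right\}\right).
\]
When $d=T$ and $\eps=1$, this is $\tOmega(T^{3/5})$, while the stochastic rate is $\tTheta(\sqrt T)$. The hard sequences have a point of zero loss, so no multiplicative approximation of the optimal loss avoids the bound. We also prove a polynomial separation for smooth quadratic losses, although there is none for linear losses.

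The reduction resembles the incremental erasure idea of Aryanfard, Henzinger, Saulpic and Sricharan~\cite{AHSS25}: it asks many queries about one secret and never takes an update back. Its new feature is that the queries are produced by the noise that the learner has to add for privacy.
\end{abstract}

\section{Introduction}

In online convex optimization, a learner picks a point in each of $T$ rounds and then sees a convex loss function. Its \emph{regret} is its total loss minus that of the best fixed point. When each loss is the data of one person, we want the entire sequence of points to be differentially private~\cite{DMNS06}. This is the basic optimization problem in the continual release model~\cite{DNPR10,CSS11}, and it has been studied since the work of Jain, Kothari and Thakurta~\cite{JKT12}.

Consider $1$-Lipschitz losses on the unit ball of $\R^d$. Without privacy, the optimal regret is $\Theta(\sqrt T)$, whether the losses are i.i.d.\ or adversarial~\cite{Zin03}. With approximate privacy, an offline algorithm can find a point whose total loss is within $\tO(\sqrt d/\eps)$ of the optimum~\cite{BST14}. For i.i.d.\ losses the optimal rate is $\tTheta(\sqrt T+\sqrt d/\eps)$, both offline~\cite{BFTT19} and online~\cite{AFKT23a}.

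For an oblivious adversary, who fixes an arbitrary sequence before the first round, the published upper bounds are polynomially larger~\cite{KMS21,AKST23,AKLT24}. The only lower bounds were those inherited from the offline problem, as noted in~\cite{AFKT23b}. Asi, Koren, Liu and Talwar~\cite[Section~1.2]{AKLT24} point out that it is unknown whether the online and stochastic rates agree under privacy.

\question{Question 1}{Can a private learner achieve regret $\tO(\sqrt T+\sqrt d/\eps)$ against every oblivious sequence of convex Lipschitz losses?}

We prove that it cannot. One may then hope that a mild relaxation restores the offline rate. For several insertions-only statistics, a small multiplicative error turns polynomial additive error into polylogarithmic error~\cite{AHSS25}. Also, the offline rate is attainable for linear losses~\cite{AS17}, which suggests that nonsmoothness might be the obstacle.

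\question{Question 2}{Does the gap disappear if the learner may exceed the optimal loss by a multiplicative factor, or if the losses are smooth?}

We show that a polynomial gap remains under each of these relaxations.

\subsection{Our Results}

\begin{table}[t]
\caption{Regret under $(\eps,\delta)$-differential privacy, for $T\ge\sqrt d/\eps$. Logarithmic factors in $T$, $d$ and $1/\delta$ are suppressed. A sequence is realizable if its losses are nonnegative and have a common zero.}
\label{tab:results}
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
\toprule
\textbf{Adversary} & \textbf{Losses} & \textbf{Regret} & \textbf{Reference}\\
\midrule
stochastic & Lipschitz & $\Theta(\sqrt T+\sqrt d/\eps)$ & \cite{BFTT19,AFKT23a}\\
oblivious & linear & $O(\sqrt T+\sqrt d/\eps)$ & \cite{AS17}, with Gaussian noise\\
\midrule
oblivious & Lipschitz & $O(d^{1/4}\sqrt{T/\eps})$ & \cite{KMS21}\\
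 & Lipschitz & $O(\sqrt T+T^{1/3}\sqrt d/\eps^{2/3})$ & \cite{AKLT24}\\
 & Lipschitz, realizable & $O(d^{3/2}/\eps)$ & \cite{AFKT23b}\\
 & Lipschitz & $\Omega(\sqrt T+\sqrt d/\eps)$ & \cite{BST14,BFTT19}\\
\midrule
oblivious & Lipschitz, realizable & $\Omega(\min\{d^{3/8}T^{1/4}/\eps^{3/4},\,d^{3/5}/\eps\})$ & \textbf{Theorem~\ref{thm:main}}\\
 & smooth quadratic & $\Omega(\min\{d^{2/5}T^{1/5}/\eps^{4/5},\,d^{4/7}/\eps\})$ & \textbf{Theorem~\ref{thm:quad}}\\
\bottomrule
\end{tabular}
\end{table}

In the following statements, $c>0$ and $d_0$ are absolute constants, and
\begin{equation}\label{eq:regime}
d\ge d_0,\qquad 0<\eps\le1,\qquad T\ge\sqrt d/\eps,\qquad 0\le\delta\le10^{-4}/T.
\end{equation}
For shorter horizons the offline bound is already linear in $T$.

\paragraph*{Question 1.} Our main result holds for every private learner, with no restriction on its form or its running time.

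\begin{theorem}\label{thm:main}
Assume \eqref{eq:regime}. For every $(\eps,\delta)$-DP learner for convex $1$-Lipschitz losses on the unit ball of $\R^d$, there is a realizable sequence of $T$ such losses on which its expected total loss, and hence its expected regret, is at least
\[
c\cdot\min\left\{\frac{d^{3/8}\,T^{1/4}}{\eps^{3/4}(\ln d)^{1/4}},\ \frac{d^{3/5}}{\eps\,(\ln d)^{2/5}}\right\}.
\]
\end{theorem}

Up to logarithms, the first term is $\sqrt d/\eps$ multiplied by $(\eps T/\sqrt d)^{1/4}$. So the cost of privacy starts to grow polynomially with the horizon as soon as the offline problem becomes nontrivial, and it keeps growing until $T\approx d^{9/10}/\eps$. In particular, no learner has regret $\tO(\sqrt T+d^{\gamma}/\eps)$ for a constant $\gamma<3/5$.

\paragraph*{Question 2.} The optimal loss in Theorem~\ref{thm:main} is zero, which has an immediate consequence.

\begin{corollary}
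Assume \eqref{eq:regime}, and suppose that an $(\eps,\delta)$-DP learner satisfies $\E\sum_tf_t(z_t)\le\eta\cdot\min_z\sum_tf_t(z)+\alpha$ on all sequences of nonnegative convex $1$-Lipschitz losses. Then $\alpha$ is at least the bound of Theorem~\ref{thm:main}, however large $\eta$ is.
\end{corollary}

The same framework applies to smooth losses, with a smaller exponent.

\begin{theorem}\label{thm:quad}
Assume \eqref{eq:regime}. For every $(\eps,\delta)$-DP learner for convex quadratic losses that are $1$-Lipschitz and $1$-smooth on the unit ball of $\R^d$, there is a sequence of $T$ such losses on which its expected regret is at least
\[
c\cdot\min\left\{d^{2/5}\,T^{1/5}/\eps^{4/5},\ d^{4/7}/\eps\right\}.
\]
\end{theorem}

These theorems answer both questions, but they do not determine the minimax regret. For $d=T$ and $\eps=1$, it lies between $\tOmega(T^{3/5})$ and the bound $\tO(T^{3/4})$ of~\cite{KMS21}. We also make no claim about sequences that are both smooth and realizable.

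\subsection{Technical Overview}

This overview is informal and ignores constants and logarithms. We write a point as $z=(a,w)$ with $a,w\in\R^D$ and $D=\lfloor d/2\rfloor$. The sequence consists of $m$ phases of $n$ rounds each.

\subsubsection{Queries that are never taken back}

Lower bounds under continual release usually load a secret, insert a query, read the answer, and undo the query~\cite{JRSS23,JKRSS23}. The last step destroys a regret bound. If a linear loss is followed by its negative, a learner that stands still does as well as any fixed point.

Aryanfard et al.~\cite{AHSS25} met a similar obstacle in graph streams without deletions. They give each query a fresh layer of the graph and leave that layer in place, so that the final graph contains all queries. Our construction is similar, with directions in place of layers. Phase $j$ has a fresh random direction $y_j$. Each of its rounds holds a noisy copy of $y_j$ and asks for $\ip{a,y_j}\gtrsim1/\sqrt m$. The single point $a^*\propto\sum_jy_j/\sqrt m$ meets all these requests, so no request has to be cancelled.

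On its own, this instance is easy. From $n$ noisy copies, a private learner can compute a unit vector whose inner product with $y_j$ is about $\eps n/\sqrt D$. It meets the request by playing this vector scaled to length
\[
\nu=\frac{\sqrt D}{\eps n\sqrt m}.
\]
Such a play consists mostly of noise, and so far the noise costs nothing.

\subsubsection{Turning the learner's noise into queries}

We add a secret random matrix $A$ and penalize the distance $e=|w-Aa|$. The comparator takes $w^*=Aa^*$. The learner, however, needs new noise in every phase. To avoid the penalty it must therefore output $A$ applied to $m$ essentially independent vectors. These are $m$ matrix--vector queries to the same secret, chosen by the learner itself.

The rounds cannot contain $A$ exactly, since a value shared by many records can be released privately. So some rounds hold a copy $A_t=A+\sigma_tG_t$ with Gaussian noise of scale $\sigma_t$, and the others hold no copy. A fingerprinting argument shows that the $m$ queries cannot be answered if $\sum_t1/\sigma_t\lesssim\sqrt{mD}/\eps$.

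A round with a copy charges $(|w-A_ta|-\sigma_t)_+$, which is zero at the comparator. This parallels the second idea of~\cite{AHSS25}: a fingerprinting instance resists multiplicative error when it only requires telling zero from nonzero. We draw $\sigma_t$ with constant density $\kappa$. The expected charge is then about $\kappa e^2$, while $\E[1/\sigma_t]$ exceeds $\kappa$ only by a logarithmic factor. Thus we can afford $\kappa\approx\sqrt{mD}/(\eps mn)=\nu$.

In each round the learner now either misses the request and pays $1/\sqrt m$, or meets it and pays $\kappa\nu^2\approx\nu^3$. Choosing $m$ to make the two equal gives the first term of Theorem~\ref{thm:main}.

\subsubsection{Showing that the queries are new}

The learner might try to reuse a few directions on which it has already learned $A$. We rule this out by working with the nuclear norm of the matrix $M$ whose columns are the phase averages of $a$. Each column splits into a part explained by the earlier columns and a remainder. The first part is weakly correlated with $y_j$, because $y_j$ is independent of the past. The remainder is weakly correlated with $y_j$ because of privacy. Both correlations are controlled by $\nuc M$, so a learner that meets the requests has large $\nuc M$. The nuclear norm is also exactly the signal in the fingerprinting attack on $A$. Privacy is the dominant term as long as $\eps n\gtrsim\sqrt m$, and this condition is the source of the exponent $3/5$.

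\subsection{Related Work}

\paragraph{Private online learning.} Table~\ref{tab:results} lists the closest results. The polynomial lower bounds for prediction from experts in~\cite{AFKT23a,LY26} use an adversary that reacts to the learner. The lower bound of~\cite{AKLT24} allows an oblivious adversary, but it concerns experts and applies only to a family of low-switching algorithms. Recent lower bounds for private online classification~\cite{San26} and for continual counting~\cite{BDL26} are polylogarithmic in $T$.

\paragraph{Continual release.} Sequential embedding is due to Jain, Raskhodnikova, Sivakumar and Smith~\cite{JRSS23}. Their selection problem requires a nearly optimal answer for every prefix, which a low-regret learner need not provide. Our reduction resembles that of~\cite{AHSS25}, as described above. We use none of its theorems.

\paragraph{Proof techniques.} Fingerprinting lower bounds originate in~\cite{BUV18,DSSUV15}. Lemma~\ref{lem:fp} is a version of the Gaussian score attack~\cite{KLSU19,CWZ21}. The trace inequality in Section~\ref{sec:spread} is the one behind full-matrix AdaGrad~\cite{DHS11}. Marsden, Sharan, Sidford and Valiant~\cite{MSSV22} combine nearly orthogonal directions with a penalty defined by a hidden matrix, in order to prove memory lower bounds for convex optimization. Our instance has a similar shape. Here it is privacy that forces the learner to produce independent vectors, and the matrix is spread over noisy copies.

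\section{Preliminaries}

\paragraph*{Notation.} We write $[k]=\{1,\dots,k\}$ and $(s)_+=\max\{s,0\}$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector and the Frobenius norm of a matrix. The operator and nuclear norms are $\op\cdot$ and $\nuc\cdot$, and $S^+$ is the pseudoinverse of $S$. Absolute constants $c,C>0$ may change from line to line. We set $D=\lfloor d/2\rfloor$ and assume that $D$ is sufficiently large. A quantity is \emph{negligible}, written $\negl$, if its absolute value is at most $C\exp(-cD^{2/5})$. This property survives multiplication by a fixed power of $D$.

\paragraph*{Online convex optimization.} Let $\ball$ be the unit ball of $\R^d$. We write its points as $z=(a,w)$ with $a,w\in\R^D$, ignoring the last coordinate if $d$ is odd. In round $t\in[T]$, a learner plays $z_t\in\ball$ as a function of $f_1,\dots,f_{t-1}$ and its own randomness. Its regret is $\sum_tf_t(z_t)-\min_{z\in\ball}\sum_tf_t(z)$. A sequence is \emph{realizable} if all $f_t$ are nonnegative and some $z\in\ball$ has $f_t(z)=0$ for all $t$.

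\paragraph*{Differential privacy.} Two distributions $P,P'$ are $(\eps,\delta)$-close if $P(S)\le e^\eps P'(S)+\delta$ and $P'(S)\le e^\eps P(S)+\delta$ for all events $S$. An algorithm is $(\eps,\delta)$-DP if its output distributions on any two inputs that differ in one entry are $(\eps,\delta)$-close. For a learner, the input is any sequence of losses from its class, realizable or not, and the output is $(z_1,\dots,z_T)$. Closeness implies $P(S)-P'(S)\le(1-e^{-\eps})P(S)+\delta\le\eps+\delta$. The triangle inequality then gives the following fact.

\begin{fact}\label{fact:tv}
Changing $K$ entries of the input moves the output of an $(\eps,\delta)$-DP algorithm by at most $K(\eps+\delta)$ in total variation distance.
\end{fact}

\paragraph*{Gaussian estimates.} A \emph{normalized Gaussian} vector in $\R^D$, or matrix in $\R^{D\times D}$, has independent $\mathcal N(0,1/D)$ entries.

\begin{fact}[see \cite{DS01,BLM13}]\label{fact:gauss}
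For a normalized Gaussian vector $y$ and matrix $G$,
\[
\Pr[|y|>2]\le e^{-D/2},\qquad \Pr[|y|^2<3/4]\le e^{-D/64},\qquad \Pr[\op G>3]\le e^{-D/2}.
\]
Moreover, $\E\op G\le2$ and $\E\op G^2\le5$, and every fixed moment of $|y|$ and of $\op G$ is bounded independently of $D$.
\end{fact}

\paragraph*{Fingerprinting.} We use the next lemma twice, once for the directions and once for the secret matrix. Appendix~\ref{apx:fp} contains a proof.

\begin{lemma}\label{lem:fp}
Let $\eps\le1$ and $s_1,\dots,s_k>0$. Let $\mu,Z_1,\dots,Z_k$ be independent standard Gaussian vectors in $\R^q$. Let $O$ be the output of an $(\eps,\delta)$-DP algorithm, run with independent randomness on $(\mu+s_iZ_i)_{i\in[k]}$. Let $H(\mu,o)=h(o)-Q(o)\mu$, where $h(o)\in\R^q$ and $Q(o)\in\R^{q\times q}$ are bounded. Suppose that $|\ip{H(\mu,o),Z}|\le b(\mu,Z)$ for all $\mu,o,Z$. Then
\[
\E\bigl[\ip{H(\mu,O),\mu}+\tr Q(O)\bigr]\le\sum_{i=1}^k\frac1{s_i}\Bigl(2\eps\,\E|H(\mu,O)|+2\delta\,\E\,b(\mu,Z_i)\Bigr).
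\]
\end{lemma}

\section{A Framework for Regret Lower Bounds}\label{sec:framework}

Both theorems use the same random data. They differ in the noise scales and in the way the data are turned into losses.

\paragraph*{Hidden matrix gadgets.} A \emph{record} is a triple $X=(v,\sigma,A')$ with $v\in\R^D$ and $\sigma\in(0,1]\cup\{\infty\}$. Its last entry is a $D\times D$ matrix if $\sigma<\infty$, and is $\bot$ otherwise. A \emph{gadget} consists of positive integers $m,n$ with $N:=mn\le T$, a distribution $\Pi$ on $(0,1]\cup\{\infty\}$, and a map $X\mapsto g^X$ from records to the learner's class of losses. We require that
\begin{enumerate}
\item[(G1)] $2\eps n\ge\sqrt m$, and
\item[(G2)] $\E J^2\le4mD/\eps^2$, where $J=\sum_{t=1}^N1/\sigma_t$ for independent $\sigma_t\sim\Pi$, and $1/\infty=0$.
\end{enumerate}
Algorithm~\ref{alg:reduction} generates the losses. It never looks at the learner's plays, so it is an oblivious adversary. All of its random choices are independent.

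\begin{algorithm}[t]
\DontPrintSemicolon
\caption{The loss sequence of a gadget}\label{alg:reduction}
Draw a normalized Gaussian matrix $A$ and normalized Gaussian vectors $y_1,\dots,y_m$.\;
\For{$j=1,\dots,m$}{
  \For{$t\in P_j:=\{(j-1)n+1,\dots,jn\}$}{
    Draw $\sigma_t\sim\Pi$, a normalized Gaussian vector $\xi_t$ and a normalized Gaussian matrix $G_t$.\;
    Set $v_t=y_j+\xi_t$. Set $A_t=A+\sigma_tG_t$ if $\sigma_t<\infty$, and $A_t=\bot$ otherwise.\;
    Output the loss $g_t=g^{X_t}$, where $X_t=(v_t,\sigma_t,A_t)$.\;
  }
}
Output the zero function in the remaining $T-N$ rounds.\;
\end{algorithm}

Run an $(\eps,\delta)$-DP learner on this sequence, and let $(\bar a_j,\bar w_j)$ be the average of its plays over $P_j$. Let $M$ and $W$ be the $D\times m$ matrices with columns $\bar a_j$ and $\bar w_j$. Define
\[
\Gamma=\E\sum_{j=1}^m\ip{\bar a_j,y_j},\qquad \Lambda=\E\nuc M,\qquad \calE=\bigl(\E|W-AM|^2\bigr)^{1/2}.
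\]
So $\Gamma$ measures how well the learner follows the directions, and $\calE$ measures its error on the secret matrix. The next two lemmas relate both quantities to $\Lambda$.

\begin{lemma}\label{lem:spread}
$\Gamma\le\dfrac{2\eps n+\sqrt{2m}}{\sqrt D}\,\Lambda+2\delta N$.
\end{lemma}

\begin{lemma}\label{lem:secret}
$\Lambda\le7\sqrt m\,\calE+24\,\delta m\sqrt{mD}/\eps$.
\end{lemma}

Together they give the only consequence of this section that we need later.

\begin{lemma}\label{lem:tradeoff}
If $\eps\le1$ and $\delta N\le10^{-4}$, then for every gadget and every $(\eps,\delta)$-DP learner,
\[
\Gamma\le35\,\eps n\sqrt{m/D}\;\calE+\sqrt m/64.
\]
\end{lemma}

\begin{proof}
By (G1), $2\eps n+\sqrt{2m}\le5\eps n$. Substituting Lemma~\ref{lem:secret} into Lemma~\ref{lem:spread} gives
\[
\Gamma\le35\,\eps n\sqrt{m/D}\;\calE+120\,\delta N\sqrt m+2\delta N.
\]
The last two terms sum to at most $122\cdot10^{-4}\sqrt m\le\sqrt m/64$.
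\end{proof}

\subsection{Following the Directions Requires Large Nuclear Norm}\label{sec:spread}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Let $S_0=0$ and $S_j=(\sum_{i\le j}\bar a_i\bar a_i^\top)^{1/2}$. Then $\tr S_j$ is the nuclear norm of the first $j$ columns of $M$. Put $\Delta_j=S_j-S_{j-1}$. The matrix square root is operator monotone, so $\Delta_j\succeq0$. Also $\sum_j\tr\Delta_j=\nuc M$, and the triangle inequality for the nuclear norm gives $\tr\Delta_j\le|\bar a_j|\le1$.

\paragraph*{Splitting a column.} Let $x_j=S_j^+\bar a_j$. Since $\bar a_j\bar a_j^\top\preceq S_j^2$, the vector $\bar a_j$ lies in the range of $S_j$, and $x_jx_j^\top\preceq S_j^+S_j^2S_j^+\preceq I$. Hence $|x_j|\le1$ and
\begin{equation}\label{eq:split}
\bar a_j=S_jx_j=S_{j-1}x_j+u_j,\qquad\text{where } u_j=\Delta_jx_j\text{ and }|u_j|\le\tr\Delta_j\le1.
\end{equation}
Expanding $S_{j-1}^2=(S_j-\Delta_j)^2$ gives $\bar a_j\bar a_j^\top=S_j\Delta_j+\Delta_jS_j-\Delta_j^2$. The range of $\Delta_j$ lies in that of $S_j$, because $0\preceq\Delta_j\preceq S_j$. Therefore
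\begin{equation}\label{eq:trace}
x_j^\top S_{j-1}x_j\le x_j^\top S_jx_j=\tr(S_j^+\bar a_j\bar a_j^\top)=2\tr\Delta_j-\tr(\Delta_jS_j^+\Delta_j)\le2\tr\Delta_j.
\end{equation}

\paragraph*{The part explained by the past.} The matrix $S_{j-1}$ is determined by plays made before phase $j$, so it is independent of $y_j$. Thus $\E[y_j^\top S_{j-1}y_j]=\E[\tr S_{j-1}]/D\le\Lambda/D$. By Cauchy--Schwarz and \eqref{eq:trace},
\begin{equation}\label{eq:old}
\E\sum_j\ip{S_{j-1}x_j,y_j}\le\Bigl(\E\sum_jx_j^\top S_{j-1}x_j\Bigr)^{1/2}\Bigl(\E\sum_jy_j^\top S_{j-1}y_j\Bigr)^{1/2}\le\sqrt{2m/D}\;\Lambda.
\end{equation}

\paragraph*{The remainder.} Fix $j$, and condition on all random choices of Algorithm~\ref{alg:reduction} except $y_j$ and $(\xi_t)_{t\in P_j}$. Each $v_t$ with $t\in P_j$ enters only one loss. So the plays are an $(\eps,\delta)$-DP function of the $n$ vectors $\sqrt D\,v_t=\mu+Z_t$, where $\mu=\sqrt D\,y_j$ and $Z_t=\sqrt D\,\xi_t$. The vector $u_j$ is a function of the plays, and $|u_j|\le1$.

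Apply Lemma~\ref{lem:fp} with $h=u_j$, $Q=0$, all scales equal to $1$, and $b(\mu,Z)=|Z|$. We have $\E|Z_t|\le\sqrt D$. After removing the conditioning and dividing by $\sqrt D$, we obtain
\begin{equation}\label{eq:new}
\E\ip{u_j,y_j}\le\frac{2\eps n}{\sqrt D}\,\E|u_j|+2\delta n.
\end{equation}
By \eqref{eq:split}, $\sum_j\E|u_j|\le\Lambda$. Summing \eqref{eq:new} over $j$ and adding \eqref{eq:old} proves the lemma.
\end{proof}

\subsection{Large Nuclear Norm Forces Error on the Secret}

\begin{proof}[Proof of Lemma~\ref{lem:secret}]
Let $M=U\Sigma V^\top$ be a compact singular value decomposition, and set $B=UV^\top\in\R^{D\times m}$, with $B=0$ if $M=0$. The matrix $B$ is a function of the plays, and
\[
\op B\le1,\qquad|B|\le\sqrt m,\qquad\tr(MB^\top)=\nuc M.
\]
Write $R=W-AM$.

Condition on all $\sigma_t$, $y_j$ and $\xi_t$. The plays are then an $(\eps,\delta)$-DP function of the matrices $\sqrt D\,A_t=\mu+\sigma_tZ_t$ from the rounds with $\sigma_t<\infty$. Here $\mu=\sqrt D\,A$ and $Z_t=\sqrt D\,G_t$ are standard Gaussian in $\R^{D\times D}$. We apply Lemma~\ref{lem:fp} to
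\[
H=RB^\top=WB^\top-\mu\,MB^\top/\sqrt D.
\]
The linear map $Q\colon\mu\mapsto\mu MB^\top/\sqrt D$ acts separately on each of the $D$ rows of $\mu$, so $\tr Q=\sqrt D\,\nuc M$. For the other terms, we have $|H|\le|R|$ and
\[
|\ip{H,\mu}|=\sqrt D\,|\ip{R,AB}|\le\sqrt{mD}\,\op A\,|R|.
\]
Every column of $R$ has norm at most $1+\op A$, whatever the plays are. Hence
\[
|\ip{H,Z}|=|\ip{R,ZB}|\le m\,(1+\op A)\,\op Z=:b(\mu,Z).
\]
Since $A$ and $Z_t$ are independent, Fact~\ref{fact:gauss} gives $\E\,b(\mu,Z_t)\le6m\sqrt D$.

Lemma~\ref{lem:fp}, averaged over the conditioning, now yields
\[
\sqrt D\,\Lambda\le\sqrt{mD}\;\E\bigl[\op A\,|R|\bigr]+2\eps\,\E\bigl[J\,|R|\bigr]+12\,\delta m\sqrt D\;\E J.
\]
By Cauchy--Schwarz, Fact~\ref{fact:gauss} and (G2), the three expectations on the right are at most $3\calE$, $2\sqrt{mD}\,\calE/\eps$ and $2\sqrt{mD}/\eps$, respectively. Dividing by $\sqrt D$ completes the proof.
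\end{proof}

\section{Gadgets for Lipschitz and Quadratic Losses}

We now construct a gadget for each theorem. Both use the comparator
\[
a^*=\frac1{8\sqrt m}\sum_{j=1}^my_j,\qquad w^*=Aa^*,\qquad z^*=(a^*,w^*).
\]
Call a record $(v,\sigma,A')$ \emph{tame} if $|v|\le4$ and either $\sigma=\infty$ or $\op{A'}\le6$. Records that are not tame will be mapped to the zero function.

\begin{lemma}\label{lem:comparator}
Let $m\le D^{3/5}$ and fix $t\in[N]$. Except with negligible probability, $z^*\in\ball$, the record $X_t$ is tame, $\ip{v_t,a^*}\ge1/(16\sqrt m)$, and $|w^*-A_ta^*|\le\sigma_t$ whenever $\sigma_t<\infty$.
\end{lemma}

\begin{proof}
Let $t\in P_j$. The vector $s=8a^*$ is a normalized Gaussian. By Fact~\ref{fact:gauss}, except with negligible probability we have $|s|,|y_j|,|\xi_t|\le2$, $|y_j|^2\ge3/4$, and $\op A,\op{G_t}\le3$. In that case $X_t$ is tame, $|a^*|\le1/4$ and $|w^*|\le3/4$, so $z^*\in\ball$. If $\sigma_t<\infty$, then also $|w^*-A_ta^*|=\sigma_t|G_ta^*|\le\sigma_t$.

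It remains to bound
\[
8\sqrt m\,\ip{v_t,a^*}=|y_j|^2+\Bigl\langle y_j,\sum_{i\ne j}y_i\Bigr\rangle+\sqrt m\,\ip{\xi_t,s}.
\]
Given $y_j$ with $|y_j|\le2$, the second term is a centered Gaussian of variance at most $4m/D$. The same holds for the third term, given $s$ with $|s|\le2$. So each is below $-1/8$ with conditional probability at most $\exp(-D/(512m))$, which is negligible. Otherwise the sum is at least $1/2$.
\end{proof}

\subsection{Realizable Lipschitz Losses}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $L=\ln D$ and
\[
\tau=\min\Bigl\{\eps T,\ \frac{D^{9/10}}{L^{3/5}}\Bigr\},\qquad m=\Bigl\lfloor\frac{\tau^{3/2}L^{1/2}}{D^{3/4}}\Bigr\rfloor,\qquad n=\Bigl\lfloor\frac\tau{\eps m}\Bigr\rfloor,\qquad\kappa=\frac{\sqrt{mD}}{\eps NL},\qquad\theta=\frac1{\sqrt D}.
\]

\paragraph*{Gadget construction.} The distribution $\Pi$ has density $\kappa$ on $[\theta,1]$ and puts its remaining mass on $\infty$. For the record $X_t$, define
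\[
F_t(a,w)=\Bigl(\frac1{16\sqrt m}-\ip{v_t,a}\Bigr)_++\ind{\sigma_t<\infty}\,\bigl(|w-A_ta|-\sigma_t\bigr)_+.
\]
Let $g_t=F_t/11$ if $X_t$ is tame, and $g_t=0$ otherwise. The function $g_t$ is convex, is $1$-Lipschitz, and maps $\ball$ into $[0,2]$.

\paragraph*{Validity of the parameters.} Since $\tau\ge\sqrt D$, we have $m\ge1$. The bound $\tau\le D^{9/10}/L^{3/5}$ gives $m^{3/2}\le\tau$, and in particular $m\le D^{3/5}$. Thus $\tau/(\eps m)\ge1$, and rounding loses at most a factor of two:
\[
\tau/2\le\eps N\le\tau,\qquad 2\eps n\ge\tau/m\ge\sqrt m.
\]
This proves $N\le T$ and (G1). Next, $\kappa\le2(\sqrt D/\tau)^{1/4}L^{-3/4}\le1$, so $\Pi$ is a probability distribution. Finally,
\[
\E J=N\kappa\ln(1/\theta)=\frac{\sqrt{mD}}{2\eps},\qquad\operatorname{Var}J\le N\,\E[\sigma_t^{-2}]\le\frac{N\kappa}\theta\le\frac{mD}{\eps^2},
\]
which proves (G2).

\paragraph*{The expected loss.} The play $z_t$ is independent of $(\xi_t,\sigma_t,G_t)$, also conditionally on $A$ and the $y_j$. Let $\psi(e)=\kappa\int_\theta^1(e-s)_+\,ds$, a convex nondecreasing function. We use Jensen's inequality first over $\xi_t$ and $G_t$, and then over the rounds of each phase. With $e_j=|\bar w_j-A\bar a_j|$, this gives
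\begin{equation}\label{eq:jensen}
\E\sum_{t=1}^NF_t(z_t)\ge n\sum_{j=1}^m\E\Bigl(\frac1{16\sqrt m}-\ip{\bar a_j,y_j}\Bigr)_++n\sum_{j=1}^m\E\,\psi(e_j).
\end{equation}
Both sums are nonnegative. We claim that their total is at least $cN/\sqrt m$.

If $\Gamma\le\sqrt m/32$, the first term on the right of \eqref{eq:jensen} is at least $n(\sqrt m/16-\Gamma)\ge N/(32\sqrt m)$.

Suppose instead that $\Gamma>\sqrt m/32$. Then Lemma~\ref{lem:tradeoff} gives
\begin{equation}\label{eq:Elarge}
\calE\ge\frac{\sqrt D}{2240\,\eps n}.
\end{equation}
For $\theta\le e\le4$, restrict the integral defining $\psi$ to $[\theta,\theta+(e-\theta)/8]\subseteq[\theta,1]$. This shows that for all $e\in[0,4]$,
\[
\psi(e)\ge\frac\kappa{10}(e-\theta)_+^2\ge\frac\kappa{20}(e^2-2\theta^2).
\]
Now $e_j\le1+\op A$. So $e_j\le4$ unless $\op A>3$, and $\E\bigl[e_j^2\,\ind{\op A>3}\bigr]$ is negligible by Cauchy--Schwarz and Fact~\ref{fact:gauss}. As $\sum_j\E e_j^2=\calE^2$, we get
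\[
\sum_j\E\,\psi(e_j)\ge\frac\kappa{20}\Bigl(\calE^2-\frac{3m}D\Bigr).
\]
By \eqref{eq:Elarge} and $m(\eps n)^2\le\tau^2\le D^{9/5}$, we have $m/D\le CD^{-1/5}\calE^2$. Hence the second term on the right of \eqref{eq:jensen} is at least
\[
\frac{n\kappa\,\calE^2}{40}\ge\frac{c\,\kappa D}{\eps^2n}=c\,\frac N{\sqrt m}\cdot\frac{m^2D^{3/2}}{(\eps N)^3L}\ge\frac c4\cdot\frac N{\sqrt m}.
\]
The last step uses $\eps N\le\tau$ and $m\ge\frac12\tau^{3/2}L^{1/2}D^{-3/4}$. This proves the claim.

The quantity $\sup_{z\in\ball}F_t(z)$ has bounded second moment, and $X_t$ is tame except with negligible probability. So replacing $F_t$ by $11g_t$ changes the expected loss of a round by a negligible amount. Since $m\le D^{3/5}$, we conclude that
\begin{equation}\label{eq:gloss}
\E\sum_tg_t(z_t)\ge cN/\sqrt m.
\end{equation}

\paragraph*{Making the sequence realizable.} Call a round $t\le N$ \emph{spoiled} if $z^*\notin\ball$ or $g_t(z^*)>0$. Let $f_t=0$ in spoiled rounds, and $f_t=g_t$ in all other rounds. The sequence $(f_t)$ is always realizable: either it vanishes at $z^*\in\ball$, or it is identically zero. By Lemma~\ref{lem:comparator}, the number $K$ of spoiled rounds satisfies $\E K\le N\cdot\negl$.

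Fix all random choices of Algorithm~\ref{alg:reduction}, and let $(z'_t)$ be the learner's plays on $(f_t)$. By Fact~\ref{fact:tv}, the distributions of $(z'_t)$ and $(z_t)$ are within total variation distance $K(\eps+\delta)$. All losses lie in $[0,2]$. Taking expectations over the learner, and then over the sequence, gives
\[
\E\sum_tf_t(z'_t)\ge\E\sum_tg_t(z_t)-2N(\eps+\delta)\,\E K-2\,\E K.
\]
Since $(\eps+\delta)N\le D+1$, the two subtracted terms total $N\cdot\negl$. By \eqref{eq:gloss}, some fixed realizable sequence therefore has expected loss at least
\[
\frac{cN}{\sqrt m}\ge\frac{c\,D^{3/8}\tau^{1/4}}{2\eps L^{1/4}}.
\]
Substituting the value of $\tau$ gives the theorem.
\end{proof}

\subsection{Smooth Quadratic Losses}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Let $m$ be the largest integer with $m^{5/8}\le\eps T/\sqrt D$ and $m^{7/8}\le\sqrt D/140$. Then $1\le m\le D^{4/7}\le D^{3/5}$. Set
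\[
n=\Bigl\lfloor\frac{\sqrt D}{140\,\eps\,m^{3/8}}\Bigr\rfloor,\qquad p=m^{-1/4},\qquad\theta=m^{-1/8}.
\]

\paragraph*{Gadget construction.} The distribution $\Pi$ gives $\theta$ with probability $p$, and $\infty$ otherwise. Define
\[
F_t(a,w)=-\ip{v_t,a}+\ind{\sigma_t<\infty}\,|w-A_ta|^2.
\]
Let $g_t=F_t/78$ if $X_t$ is tame, and $g_t=0$ otherwise. For a tame record, the Hessian of $F_t$ has operator norm at most $2(1+6^2)=74$, and its gradient has norm at most $78$ on $\ball$. So $g_t$ is a convex quadratic that is $1$-Lipschitz and $1$-smooth.

\paragraph*{Validity of the parameters.} The number rounded in the definition of $n$ is at least $\sqrt m/\eps\ge1$. This gives (G1), and also
\[
\frac{m^{5/8}\sqrt D}{280\,\eps}\le N\le\frac{m^{5/8}\sqrt D}{140\,\eps}\le T.
\]
Moreover, $\E J=Np/\theta\le\sqrt{mD}/\eps$ and $\operatorname{Var}J\le Np/\theta^2=N\le mD/\eps^2$. This proves (G2).

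\paragraph*{The expected regret.} For $t\in P_j$ and fixed $z$, averaging over $(\xi_t,\sigma_t,G_t)$ turns $F_t(z)$ into
\[
-\ip{y_j,a}+p\,|w-Aa|^2+p\theta^2|a|^2.
\]
For the learner, we drop the last term and apply Jensen's inequality within each phase. With $\beta=35\eps n\sqrt{m/D}$, Lemma~\ref{lem:tradeoff} gives
\[
\E\sum_{t=1}^NF_t(z_t)\ge n\,(p\,\calE^2-\Gamma)\ge n\Bigl(p\,\calE^2-\beta\calE-\frac{\sqrt m}{64}\Bigr)\ge-n\Bigl(\frac{\beta^2}{4p}+\frac{\sqrt m}{64}\Bigr)\ge-\frac N{32\sqrt m}.
\]
The last step holds because the choice of $n$ ensures $\beta^2\le m^{1/4}/16$.

For the comparator, $\E\ip{y_j,a^*}=1/(8\sqrt m)$ and $\E|a^*|^2=1/64$. Since $p\theta^2=1/\sqrt m$,
\[
\E\sum_{t=1}^NF_t(z^*)=-\frac N{8\sqrt m}+\frac N{64\sqrt m}=-\frac{7N}{64\sqrt m}.
\]
Thus the expected gap between the learner and the comparator is at least $5N/(64\sqrt m)$.

Now replace $F_t$ by $78g_t$, and replace $z^*$ by $0$ if $z^*\notin\ball$. In each round, these changes matter only with negligible probability, by Lemma~\ref{lem:comparator}. Both $\sup_{z\in\ball}|F_t(z)|$ and $F_t(z^*)$ have bounded second moments, by Fact~\ref{fact:gauss}. So the gap changes by at most $N\cdot\negl$. Some fixed sequence therefore has expected regret at least
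\[
\frac{cN}{\sqrt m}\ge\frac{c\,m^{1/8}\sqrt D}{280\,\eps}.
\]
The choice of $m$ gives $m^{1/8}\ge c\min\{(\eps T/\sqrt D)^{1/5},D^{1/14}\}$, and the theorem follows.
\end{proof}

\appendix
\section{The Gaussian Fingerprinting Lemma}\label{apx:fp}

\begin{proof}[Proof of Lemma~\ref{lem:fp}]
We first express the left-hand side as a sum of scores, one for each sample. We then bound each score using privacy.

\paragraph*{The sum of the scores.} Write $Y_i=\mu+s_iZ_i$. Given $Y=(Y_1,\dots,Y_k)$, the vector $\mu$ has distribution $\mathcal N(\bar\mu,\lambda I)$, where $\lambda=(1+\sum_is_i^{-2})^{-1}$ and $\bar\mu=\lambda\sum_iY_i/s_i^2$. This remains true given $(Y,O)$, since $O$ depends on $\mu$ only through $Y$. Moreover,
\[
\sum_i\frac{Z_i}{s_i}-\mu=\frac{\bar\mu-\mu}\lambda\qquad\text{and}\qquad H(\mu,O)=H(\bar\mu,O)+Q(O)(\bar\mu-\mu).
\]
Given $(Y,O)$, the inner product of these two vectors therefore has expectation $\tr Q(O)$. Hence
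\begin{equation}\label{eq:score}
\E\bigl[\ip{H(\mu,O),\mu}+\tr Q(O)\bigr]=\sum_i\frac1{s_i}\,\E\ip{H(\mu,O),Z_i}.
\end{equation}

\paragraph*{A single score.} Let $P,P'$ be $(\eps,\delta)$-close, and let $\varphi$ be a function with $|\varphi|\le b$. Write $\varphi_+$ and $\varphi_-$ for its positive and negative parts. Integrating the closeness inequalities over level sets gives
\[
\E_P\varphi_+\le e^\eps\,\E_{P'}\varphi_++\delta b\qquad\text{and}\qquad\E_P\varphi_-\ge e^{-\eps}\,\E_{P'}\varphi_--\delta b.
\]
For $\eps\le1$, it follows that
\begin{equation}\label{eq:dpmean}
\E_P\varphi\le\E_{P'}\varphi+2\eps\,\E_{P'}|\varphi|+2\delta b.
\end{equation}
Let $O'$ be the output of the algorithm when $Z_i$ is replaced by an independent copy $Z_i'$. Fix $\mu,Z_1,\dots,Z_k$ and $Z'_i$. Apply \eqref{eq:dpmean} to the distributions of $O$ and $O'$, with $\varphi(o)=\ip{H(\mu,o),Z_i}$, and then average over the fixed variables.

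The vector $Z_i$ is independent of $(\mu,O')$, and $(\mu,O')$ has the same distribution as $(\mu,O)$. So $\ip{H(\mu,O'),Z_i}$ has mean zero, and its expected absolute value is at most $\E|H(\mu,O)|$. Therefore
\[
\E\ip{H(\mu,O),Z_i}\le2\eps\,\E|H(\mu,O)|+2\delta\,\E\,b(\mu,Z_i).
\]
Substituting this into \eqref{eq:score} proves the lemma.
\end{proof}

\end{document}
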